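\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cA{\mathcal A}\def\cL{\mathcal L}\def\cW{\mathcal W}
\def\g{\mathfrak g}\def\m{\mathfrak m}\def\fa{\mathfrak a}
\def\SO{\mathrm{SO}}\def\GL{\mathrm{GL}}\def\St{\mathrm{St}}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Det}{Det}\DeclareMathOperator{\vol}{vol}
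\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\mon}{mon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The 2-parity conjecture for regular motives and products of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a totally real field, we show that the rank of the 2-adic Bloch--Kato Selmer group has
the parity predicted by the root number for every regular pure symplectic compatible system,
of any dimension, and for the odd cohomology of every product of curves of genus at most 2.
Nothing is assumed about the reduction at any prime, the mod 2 representation, or
Tate--Shafarevich groups. The proof (1) builds a sign for $(\varphi,\Gamma)$-modules that
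makes the conjecture constant in arbitrary 2-adic families; (2) uses Taylor--Wiles primes
to remove a Selmer group of even rank; (3) reads off the root number from Arthur's
multiplicity formula once the Selmer group is gone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sintro}

Let $F$ be a totally real number field with absolute Galois group $G_F$. Let $E/\Q_2$ be a
finite extension, enlarged whenever necessary, and fix $\bar\Q_2\cong\C$.

Call a continuous finitely ramified $E$-representation $V$ of $G_F$ \emph{symplectic} if it
has a perfect alternating pairing $V\times V\to E(1)$. The rational Tate module of a Jacobian
is the basic example. When $V$ is de Rham above 2, consider

\smallskip
\begin{tabular}{lll}
$\Sel(V)$ &=& the Bloch--Kato Selmer group $H^1_f(F,V)$ of \cite{BK},\\
$\rk V$   &=& $\dim_E\Sel(V)$, the $2^\infty$-Selmer rank in the case of a Jacobian,\\
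$w_v(V)$  &=& root number of the Weil--Deligne representation at a finite place $v$,\\
$w_\infty(V)$ &=& $\prod(-1)^k$, over all positive Hodge--Tate weights $k$ at all embeddings,\\
$w(V)$    &=& $w_\infty(V)\prod_v w_v(V)$, the global root number.
\end{tabular}

\smallskip\noindent
Here the cyclotomic character $\kappa$ has Hodge--Tate weight 1.

\begin{definition}[Pure]
A symplectic $V$ is \emph{pure} if it is de Rham above 2 and its Weil--Deligne
representation at every finite place is pure of weight $-1$.
The \emph{2-parity conjecture} for such a $V$ states that $(-1)^{\rk V}=w(V)$.
\end{definition}

\begin{definition}[Regular]
A \emph{regular form of rank $m$} is a self-dual cuspidal automorphic representation $\Pi$ of
$\GL_{2m}/F$ whose infinitesimal character at each real place is $\{\pm h_1,\dots,\pm h_m\}$,
with distinct \emph{weights} $h_i\in\frac12+\Z_{\ge0}$. It has a pure symplectic Galois
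representation $V_\Pi$, with Hodge--Tate weights $\frac12\pm h_i$.

A \emph{regular system} is a weakly compatible system of semisimple representations of $G_F$
that is regular and pure in the sense of \cite[\S5.1]{BLGGT}, and symplectic with cyclotomic
multiplier.
\end{definition}

\begin{mainthm}[2-parity]
\label{main}
Let $F$ be totally real. Then
$$
  (-1)^{\rk V}\>=\>w(V)
$$
in each of the following cases:
\begin{itemize}
\item[(1)] $V=V_\Pi$ for a regular form $\Pi$. Equivalently,
  $\rk V_\Pi\equiv\mathrm{ord}_{s=1/2}L(\Pi,s)\bmod 2$.
\item[(2)] $V$ is a 2-adic member of a regular system.
\item[(3)] $V=(V_2A_1\otimes\dots\otimes V_2A_r)(\frac{1-r}2)$, where $r$ is odd and the
  $A_i/F$ are abelian varieties of dimension at most 2.
\end{itemize}
\end{mainthm}

By the K\"unneth formula, (3) gives the 2-parity conjecture for the Selmer groups that
receive the Abel--Jacobi images of algebraic cycles on products of curves:

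\begin{corollary}
If $X/F$ is a product of curves of genus at most 2, then the 2-parity conjecture holds for
$H^{2j-1}(X_{\bar F},\Q_2(j))$ for every $j$.
\end{corollary}

\begin{example}[Multiplicative reduction]
Let $C/\Q$ be a semistable elliptic curve with $t$ primes of split multiplicative reduction,
and let $V=\mathrm{Sym}^{2m-1}(V_2C)(1-m)$. The positive Hodge--Tate weights are $1,\dots,m$,
and $w_p(V)=-1$ exactly at the split primes. So
$$
  \rk V\>\equiv\>\tfrac{m(m+1)}2+t \pmod 2 \qquad\text{for all }m\ge1.
$$
\end{example}

\section{History and overview}
\label{shistory}

For Jacobians, the usual route to parity is through Tamagawa numbers. A suitable isogeny
expresses the parity of a Selmer rank by local terms, and these are then compared with root
numbers. See \cite{DD1,DD2} for elliptic curves, \cite{DM} for abelian surfaces and
\cite{DGKM} for general Jacobians. Two of the local terms, the Tamagawa number and the
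Poonen--Stoll deficiency \cite{PS}, are computed from a regular model in \cite{Dok}, which
was the starting point of this paper.

For motives of higher weight the known results use congruences and families instead.
Nekov\'a\v r \cite{Nek1,Nek2} and Pottharst--Xiao \cite{PX} show that the conjecture is
constant in ordinary and finite slope families. Mazur--Rubin \cite{MR} compare congruent
representations. This comparison has been carried further for odd primes, in rank two by
Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}, and there is a version for Panchishkin
representations in \cite{GJS}. These are relative statements, and the cases that they start
from come from Hilbert modular forms. In the other direction, Skinner--Urban \cite{SU} and
Bella\"iche--Chenevier \cite{BC} show, under local hypotheses, that $w(V)=-1$ forces
$\Sel(V)\ne0$.

\begin{remark}
The very recent preprint \cite{G2} proves the parity conjecture for semistable principally
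polarised abelian surfaces. It quotes the finiteness of Tate--Shafarevich groups as newly
established, and mentions a second proof over totally real fields that uses \cite{BCGP}.
We have not examined the results that it quotes, and we do not use them. They may well cover
the case $r=1$ of Theorem \ref{main}(3), so we claim no priority for that case. The subject of
this paper is the remaining cases, which go beyond Tate modules of abelian varieties.
We prove nothing over general number fields, or for general Jacobians of genus at least 3.
\end{remark}

\subsection{Local part}

The Bloch--Kato condition at 2 has no meaning at a general point of a 2-adic family. Parity
only sees which of the two rulings of the quadratic space $H^1(\Q_2,V)$ contains it, and
this does extend.

\begin{mainthm}[= Theorem \ref{localsign} and Proposition \ref{special}]
\label{ilocal}
Let $V$ be a symplectic representation of $G_{\Q_2}$ with $H^0(\Q_2,V)=0$.
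Every Lagrangian $L\subset H^1(\Q_2,V)$ has an invariant $\langle L\rangle$ that is constant in
connected families, and changes sign when $L$ moves to the other ruling.
If $V$ is de Rham and $D_{\rm cris}(V)^{\varphi=1}=0$, then
$\langle H^1_f(\Q_2,V)\rangle=w_2(V)\,w_\infty(V)$.
\end{mainthm}

In rank two, this is a form of the local sign decomposition of \cite{BKNO}. The idea of
trivialising the determinant of cohomology through $D^{\psi=0}$ is due to Kato, Colmez and
Nakamura, in ranks one and two \cite{Nak1,Nak2}. In \S\ref{sglobal} we use $\langle L\rangle$
to define a global sign that is constant in families, following \cite{Nek2,PX}.

\subsection{Automorphic part}

The families need one member for which the conjecture is known. Write
$F_\infty=F(\mu_{2^\infty})$.

\begin{mainthm}[= Theorem \ref{core}]
\label{icore}
Let $\Pi$ be a regular form of rank $m\ge2$, with $[F:\Q]$ even or $m\equiv3\bmod4$. Suppose that
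\begin{itemize}
\item[(a)] $V_\Pi$ is absolutely irreducible over $F_\infty$;
\item[(b)] $\Pi$ has trivial monodromy above 2, and is supercuspidal at some place $v_0$;
\item[(c)] no weight of $\Pi$ equals $\frac12$.
\end{itemize}
If $w(V_\Pi)=-1$, then $\rk V_\Pi$ is odd.
\end{mainthm}

If the rank is even, we first deform $\Pi$ at auxiliary primes until the Selmer group
vanishes. We then deform the non-tempered parameter $\Pi\boxplus1[2]$ at one more prime.
The absence of Selmer classes forces the deformation to be endoscopic, which contradicts
Arthur's sign. The second step is Ribet's method as used in \cite{SU,BC}, with a
Taylor--Wiles prime in place of an eigenvariety. Patching near a point of characteristic 0,
with no residual hypothesis, comes from work of Pan and Newton--Thorne \cite{NT}.

In \S\ref{sproof} we remove the hypotheses, by adding auxiliary summands and moving in families.
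The same argument proves the last claim of Theorem \ref{ilocal}. The automorphic results that
we quote are stated in Appendix A as (A1)--(A7). Appendix B has the commutative algebra.

\section{Local part}
\label{slocal}

Let $A$ be a reduced affinoid $E$-algebra, $\cR_A$ the Robba ring of $\Q_2$ over $A$ in the
variable $X$, and $\Gamma=\Z_2^\times$. Write $M^*=M^\vee(1)$. Let $D$ be a symplectic
$(\varphi,\Gamma)$-module of rank $2n$ over $\cR_A$. By \cite{KPX}, $R\Gamma(D)$ is perfect,
commutes with base change and satisfies Tate duality. Put $\Det(D)=(\det R\Gamma(D))^{-1}$.

If $H^0$ vanishes at every point, then $H^1(D)$ is a quadratic space of rank $2n$ and
$\Det(D)=\bigwedge^{2n}H^1(D)$. For a Lagrangian $L\subset H^1(D)$ with basis $l_i$, lift
the dual basis to $l_i'\in H^1(D)$ and set $\vol(L)=l_1\wedge l_1'\wedge\dots\wedge l_n\wedge l_n'$.
This is independent of the choices, and over a field
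\begin{equation}\label{ruling}
  \vol(L')=(-1)^{\dim L/(L\cap L')}\vol(L).
\end{equation}

\begin{proposition}\label{eD}
There is a generator $e(D)$ of $\Det(D)$ that is compatible with symplectic isomorphisms,
base change and direct sums.
\end{proposition}

\begin{proof}
\textit{The boundary.}
Let $\cW$ be the open disc of characters of $\Gamma/\pm1$, with coordinate $T$.
The complex $[D\xrightarrow{\psi-1}D]$ in degrees 1 and 2 is perfect over
$\mathrm{Sp}A\times\cW$, and its fibre at $T=0$ is $R\Gamma(D)$ \cite[\S4.4]{KPX}.
Let $\cL$ be its inverse determinant, so that $\cL|_{T=0}=\Det(D)$.

The module $D/(\psi-1)$ is finite over $A$. So near the boundary of $\cW$ the complex is
a vector bundle $D^{\psi=1}$ of rank $2n$. There $D^{\psi=0}$ is also a vector bundle of rank
$2n$ \cite[Thm.~3.1.1]{KPX}. The Iwasawa pairing on the first bundle is the pullback under
$1-\varphi$ of a pairing on the second, and it is perfect by Tate duality
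\cite[Prop.~4.2.9]{KPX}. Hence $1-\varphi$ identifies the two bundles, and
$\cL=\det D^{\psi=0}$ near the boundary.

\textit{Sections.}
Fix $\rho$ close to 1, and let $D^I$ be the restriction of $D$ to the annulus
$|X|\in I=[\rho,\rho^{1/2}]$. Working locally on $A$, choose a basis $f_1,\dots,f_{2n}$ of $D^I$
whose Gram matrix has Pfaffian 1. For $\gamma_k=1+2^k\in\Gamma$,
$$
  \gamma_k\bigl((1+X)\varphi^k(x)\bigr)=(1+X)\varphi^k\bigl((1+X)\gamma_kx\bigr).
$$
So $\gamma_k-1$ acts on $(1+X)\varphi^k(D^I)\cong D^I$ by $Y_k=X+(1+X)(\gamma_k-1)$.
Now $\gamma_k\to1$ in operator norm on $D^I$. Therefore $u(Y_k)$ is defined for every function $u$
on the annulus when $k$ is large, and $\|u(Y_k)-u(X)\|\le\epsilon_k\|u\|$ with $\epsilon_k\to0$.
In particular the $f_i$ remain a basis for this new module structure. As in the proof of
\cite[Thm.~3.1.1]{KPX}, the pullback of this module is the restriction of $D^{\psi=0}$ to the
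annulus $\cW_k=\{|\gamma_k-1|\in I\}\subset\cW$. Thus
$$
  z_k=(1+X)\varphi^k(f_1)\wedge\dots\wedge(1+X)\varphi^k(f_{2n})
$$
generates $\cL$ on $\cW_k$. Another basis of Pfaffian 1 differs from this one by a matrix of
determinant 1. By the norm estimate, it changes $z_k$ by a factor $1+O(\epsilon_k)$.
The same holds on each boundary circle of the annulus.

\textit{Constant terms.}
A unit $u$ on a closed annulus factors uniquely as $c\,T^du_+u_-$. Here $c=c(u)\in A^\times$,
and $u_\pm-1$ is a series in $T^{\pm1}$ with no constant term and of norm less than 1.
The map $c$ is multiplicative, and can be computed on any circle in the annulus. It satisfies
$|c(u)-1|\le|u-1|$ if $|u-1|<1$, and $c(u)=u(0)$ if $u$ is a unit on the enclosed disc.
Locally on $A$, choose a generator $z$ of $\cL$ on the closed disc enclosing $\cW_k$. Then
$$
  e_k=c(z_k/z)\cdot z|_{T=0}\in\Det(D)
$$
is a generator that does not depend on $z$.

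\textit{The limit.}
On the circle $\cW_k\cap\cW_{k+1}$, the section $z_{k+1}$ is the section $z_k$ formed with
the basis $\varphi(f_i)$, which again has Pfaffian 1. So $e_{k+1}/e_k\to1$, and $e_k$ converges
to a generator $e(D)$. It is independent of the basis, so the local constructions glue.
It is independent of $\rho$, as $I$ may be enlarged. The compatibilities are clear.
\end{proof}

A module of rank one over $\cR_E$ is $\cR(\chi)$ for a character $\chi$ of $\Q_2^\times$,
so $\det M(-1)=\pm1$ is defined for every $M$.

\begin{theorem}[Local sign]\label{localsign}
There is a constant $c_0$ such that $\langle L\rangle=c_0^{-n}e(D)/\vol(L)$ has the following
properties, for symplectic $D$ with $H^0(D)=0$.
\begin{itemize}
\item[(1)] If $D=M\oplus M^*$, then $\langle H^1(M)\rangle=\det M(-1)$.
\item[(2)] $\langle L\rangle$ is a fourth root of unity, is multiplicative in direct sums,
and is constant in connected families of pairs $(D,L)$.
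\end{itemize}
\end{theorem}

\begin{proof}
(1) For any $M$, Tate duality gives a generator of $\Det(M\oplus M^*)$. Fix its sign,
depending on the rank, so that it is $\vol(H^1(M))$ when $H^0(M\oplus M^*)=0$. Let $\eta(M)$
be the ratio of $e(M\oplus M^*)$ to this generator. It is analytic in families.
It is multiplicative in direct sums: this is clear when the $H^0$ vanish, and follows in
general by unramified twisting. Scaling an extension class to 0 shows that $\eta$ is
multiplicative in exact sequences.

For $M=\cR(\chi)$, use the standard basis $e_\chi,e_{\chi^{-1}\kappa}$. Then
$z_k=(1+X)e_\chi\wedge(1+X)e_{\chi^{-1}\kappa}$ for all $k$. By \cite[\S4.1]{Nak1} this section
extends to a generator of $\cL$ on $\cW$. Up to a locally constant factor, its value at $T=0$ is
the product of the two rank one $\varepsilon$-isomorphisms. These are compatible with Tate duality
by the main theorem of \cite{Nak1}, so $\eta(\cR(\chi))$ is locally constant in $\chi$.
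The space of characters has two components, distinguished by $\chi(-1)$. They are exchanged by
$\chi\mapsto\chi^{-1}\kappa$, which changes the sign of $\eta$ by \eqref{ruling}. So
$\eta(\cR(\chi))=c_0\chi(-1)$ for some $c_0$.

The formula $\eta(M)=c_0^{\mathrm{rank}M}\det M(-1)$ now holds for trianguline $M$, and in particular for
crystalline representations. These are Zariski dense in the rigid framed deformation space of
every mod 2 representation \cite[Thm.~1.1]{BIP}, so it holds for all \'etale $M$. The same density
argument applies after a fixed unramified twist, so it holds for all $M$ of pure slope.
The slope filtration \cite{Ked} gives the general case.

(2) Over $E(\sqrt{-1})$ the module $D\oplus D$ has the form $M\oplus M^*$. So
$\langle L\rangle^2=\langle L\oplus L\rangle=\pm1$ by (1) and \eqref{ruling}.
An analytic function with finitely many values is locally constant.
\end{proof}

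An \emph{invariant} of a Weil--Deligne representation $(r,N)$ is a vector fixed by $r$ and
killed by $N$.

\begin{lemma}\label{rootconst}
In a connected family of symplectic Weil--Deligne representations with no non-zero invariants,
the root number is constant.
\end{lemma}

\begin{proof}
Any two points are joined by a chain of curves \cite[Thm.~6.1.1]{dJ}. So it is enough to
compare the two fibres of a family over $E[[t]]$. Let $\phi$ be a Frobenius element, and $r^I$
the inertia invariants. Then $w(r,N)=w(r)\det(-\phi\,|\,r^I/\ker N)$. The factor $w(r)=\pm1$
is analytic, since the inertial type is fixed, so it is constant.

The form $\langle x,Ny\rangle$ on $r^I/\ker N$ is symmetric, non-degenerate and $\phi$-invariant.
So the second factor is $(-1)^\mu$, where $\mu$ is the multiplicity of the eigenvalue 1 of $\phi$.
As there are no invariants, $\mu$ can be computed on $r^I$. On the summand of $r^I$ where
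$\phi$ is unipotent mod $t$, the same form is perfect over $E[[t]]$. The generic eigenvalues
other than 1 on that summand come in inverse pairs, so $\mu$ has the same parity in both fibres.
\end{proof}

Let $D$ be symplectic and de Rham over $\cR_E$, with $D_{\rm cris}(D)^{\varphi=1}=0$.
This says that its Weil--Deligne representation has no invariants. Then
$H^1_f(D)=\ker(H^1(D)\to H^1(D[1/t]))$, where $t=\log(1+X)$, and it is a Lagrangian
\cite[\S2]{Nak1}. Define the \emph{local defect}
$$
  \delta(D)=\langle H^1_f(D)\rangle\,w_2(D)\,w_\infty(D).
$$
Write $\St$ for the Weil--Deligne representation of a Tate curve over $\Q_2$.

\begin{proposition}\label{defect}
The defect is multiplicative, and depends only on the Weil--Deligne representation $(r,N)$.
It is trivial if $N=0$ and $r=r_1\oplus r_1^*$. In general it is a product of factors
$\delta(\tau)$, with $\tau$ an irreducible symplectic Weil representation, and factors $\delta(\St)$.
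The latter do not occur if $N=0$.
\end{proposition}

\begin{proof}
By \cite{Ber}, de Rham modules correspond to Weil--Deligne representations with an arbitrary
filtration. The construction applies with affinoid coefficients, for filtrations by subbundles.
In such a family without invariants, $H^1(D)$ and $H^1(t^{-k}D)$ are vector bundles.
For large $k$, the kernel of the map between them is $H^1_f$ at every point, of constant
dimension $n$. So $H^1_f$ is a subbundle, and $\delta$ is locally constant by
Theorem \ref{localsign} and Lemma \ref{rootconst}. The symplectic filtrations with given
weights form a connected flag variety, so $\delta$ depends only on $(r,N)$ and the weights.

If $N=0$ and $r=r_1\oplus r_1^*$, choose the filtration so that $D=M\oplus M^*$ with all the
positive weights in $M$. Then $H^1_f(D)=H^1(M)$, $w_2(D)=\det r_1(-1)$ and
$\det M(-1)=\det r_1(-1)\,w_\infty(D)$. So $\delta(D)=1$ by Theorem \ref{localsign}(1).

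Suppose $D$ and $D'$ have the same $(r,N)$. Take $H$ and $H'$ as in the last paragraph, with a
common Weil--Deligne representation and with the weights of $D$ and $D'$. Then $D\oplus H'$ and
$D'\oplus H$ have the same defect, and so $\delta(D)=\delta(D')$.

Finally, scaling the unipotent part of Frobenius reduces us to semisimple $r$. Let $r_0$ be the
trivial part of $r$. Then $N$ maps $r_0$ isomorphically to its dual part, and the two together
form a sum of copies of $\St$. Scale all the other components of $N$ to 0. This creates no
invariants. The orthogonal complement becomes a sum of representations $r_1\oplus r_1^*$
and $\tau$.
\end{proof}

\section{Global sign}
\label{sglobal}

Fix a finite set of rational primes that contains 2 and the primes ramified in $F$, and
let $S$ be the set of places above them. Call a symplectic representation $V$ of $G_{F,S}$
\emph{unexceptional} if $H^0(F_v,V)=0$ for all $v\in S$. Pure representations are unexceptional.
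Induction to $\Q$ preserves $\rk V$ and $w(V)$. We define $\delta(V)$, and the sign below,
by first inducing to $\Q$.

\begin{definition}[Global sign]
Let $V$ be unexceptional over $\Q$. For a Lagrangian $L\subset H^1(\Q_2,V)$, let $\Sel_L$ be its
preimage in $H^1(G_{\Q,S},V)$. Put
$$
  s(V)=(-1)^{\dim\Sel_L}\cdot\langle L\rangle\cdot\prod_{\ell\ne2,\infty}w_\ell(V).
$$
\end{definition}

The local cohomology vanishes at the odd primes of $S$. So the image of $H^1(G_{\Q,S},V)$ in
$H^1(\Q_2,V)$ is a Lagrangian by Poitou--Tate duality, and $s(V)$ is independent of $L$ by
\eqref{ruling}. It is multiplicative in direct sums. Taking $L=H^1_f$, we get
\begin{equation}\label{spure}
  s(V)=(-1)^{\rk V}\,w(V)\,\delta(V)\qquad\text{for pure }V.
\end{equation}

\begin{lemma}\label{hyp}
If $V=W\oplus W^*$ is unexceptional, then $s(V)=1$.
\end{lemma}

\begin{proof}
Work over $\Q$, with $L=H^1(\Q_2,W)$. By duality, $\dim\Sel_L=h^1(G_{\Q,S},W)+h^2(G_{\Q,S},W)$.
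By the Euler characteristic formula, $(-1)^{\dim\Sel_L}$ is the value of $\det W$ at complex
conjugation. The other factors of $s(V)$ are the local values $\det W_\ell(-1)$ at all primes.
The product is 1 by class field theory.
\end{proof}

Let $R$ be the universal deformation ring of a mod 2 determinant of $G_{F,S}$ \cite{Che}.
It is Noetherian, and its Cayley--Hamilton algebra $\cA$ is finite over it \cite{WE}. The points
of $\Spec R[1/2]$ are semisimple representations. Call two unexceptional points \emph{linked} if they lie
on an irreducible closed subset all of whose points are symplectic. Extend this relation by
transitivity.

\begin{proposition}\label{linked}
The symplectic points form a closed set. Linked representations have the same $s$,
and the same $w_v$ for all $v\nmid2\infty$.
\end{proposition}

\begin{proof}
First take a family of unexceptional representations over a smooth affinoid curve, and induce it to $\Q$.
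Choose a Lagrangian subbundle $L$, for instance by saturating the generic image of global cohomology.
Then $\langle L\rangle$ and the root numbers are constant by Theorem \ref{localsign} and
Lemma \ref{rootconst}. The Selmer complex for $L$ is perfect in degrees 1 and 2, and
skew-self-dual. At each point, the torsion in its $H^2$ has a perfect alternating Cassels--Tate
pairing \cite[Ch.~10]{Nek1}, \cite{PX}, so it has an even number of cyclic summands. Hence
$\dim\Sel_L$ has the parity of its generic value. Using chains of curves, $s$ and the $w_v$ are
constant on every connected rigid family of unexceptional representations.

Let $Y$ be the affine $R[1/2]$-scheme of representations of $\cA$ that are symplectic for the
standard form. The invariants of $\mathrm{Sp}$ on $Y$ are generated by traces. So $Y/\!/\mathrm{Sp}$ is a closed
subscheme of $\Spec R[1/2]$, which proves the first claim. Moreover, disjoint closed invariant
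subsets of $Y$ have disjoint closed images, also after base change to an affinoid. It follows that
being unexceptional is an open condition, and that $s$ and $w_v$ are constant on each connected
affinoid of unexceptional points. The unexceptional part of an irreducible closed subset is
connected as a rigid space \cite[Thm.~2.3.1]{Con}.
\end{proof}

We always use this in the following form. \emph{Suppose an unexceptional $V$ is in the Zariski
closure of a set $\Sigma$ of symplectic points. Then $V$ is linked to a member of $\Sigma$ that
satisfies any given open conditions satisfied by $V$.}

\section{Automorphic part}
\label{sauto}

Write $G_m$ for the form of $\SO_{2m+1}/F$ that is compact at all real places and split at all
finite ones. It exists when $[F:\Q]\,m(m+1)/2$ is even. So the hypothesis on $m$ in
Theorem \ref{icore} ensures that both $G_m$ and $G_{m+1}$ exist.

\begin{theorem}\label{core}
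Let $m$ and $\Pi$ be as in Theorem \ref{icore}, satisfying \textup{(a)--(c)}, and let $V=V_\Pi$.
If $\rk V$ is even, then $w(V)=1$.
\end{theorem}

This is the combination of Propositions \ref{lower} and \ref{eis} below. Put $\g=\mathfrak{sp}(V)$.
We have $\Sel(\g)=0$ by (A6). For $W=V$, $V(-1)$ or $\g$, purity gives
\begin{equation}\label{fg}
  H^1_f(F_v,W)=H^1(F_v,W)\quad(v\nmid2),\qquad H^1_f(F_v,W)=H^1_g(F_v,W)\quad(v\mid2).
\end{equation}

We also need an element $\sigma\in G_{F_\infty}$ that is regular semisimple on $V$. Such an element has
no eigenvalue 1. Let $\mathfrak h$ be the $E$-span of the Lie algebra of the image of $G_F$.
It is a semisimple $G_F$-module with a non-zero invariant functional $d\kappa$, so it contains the scalars
by Schur's lemma. The Sen operator lies in $\mathfrak h\otimes\C_2$ and has distinct eigenvalues.
So $\ker d\kappa$ contains regular semisimple elements, and $\sigma$ exists.

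\subsection{Auxiliary primes}\label{ssaux}

Let $S$ contain the ramified places of $\Pi$. Let $\cO$ be the ring of integers of $E$.
Let $G_0$ be the Galois group over $F$ of the maximal pro-2 extension, unramified outside $S\infty$,
of the field cut out by the semisimplified reduction of $V$.

Suppose we are given $\sigma_1,\dots,\sigma_d\in G_0$ with $\kappa(\sigma_i)=1$. For each $\nu\ge1$ choose
distinct places $q_i=q_{i,\nu}\notin S$ of norm $\equiv1\bmod2^{\nu+1}$, with Frobenius elements
tending to $\sigma_i$. We also write $q_i$ for the norm. Define $G_\nu$ like $G_0$, allowing
ramification at the $q_i$. Choose generators $\tau_i$ of their inertia groups that correspond to
one fixed generator of $\Z_2(1)$.

Let $\Phi$ be the free profinite group on the $\tau_i$ and a finite generating set of $G_0$.
Lift the map $\Phi\to G_0$ to $\Phi\to G_\nu$. This is onto, by a Frattini argument in the pro-2 group
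$\ker(G_\nu\to G_0)$. Lift the Frobenius elements to $\sigma_{i,\nu}\in\Phi$, and write $\sigma_i$
for their limit. Limits and `almost all $\nu$' refer to an ultrafilter, as in Appendix B.

Let $G_\infty$ be the inverse limit of those finite quotients of $\Phi$ that factor through
$G_\nu$ for almost all $\nu$. In it, $\sigma_i$ and $\tau_i$ commute. Its quotient by the normal
closure of the $\tau_i$ is $G_0$. The groups $G_{F_v}$ for $v\in S$ are topologically finitely
generated, so they map to $G_\infty$. Two facts pass to the limit.

\begin{itemize}
\item[(L1)] For a continuous 2-cocycle $\omega$ of $G_\infty$ with values in $E(1)$,
$$
  \sum_{v\in S}\inv_v\omega\>=\>\pm\sum_i\bigl(\omega(\sigma_i,\tau_i)-\omega(\tau_i,\sigma_i)\bigr).
$$
Indeed, scale $\omega$ to be integral and reduce it mod $2^k$. It comes from $G_\nu$ for almost all $\nu$, where this
is the reciprocity law. The real places only contribute 2-torsion.
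\item[(L2)] Consider representations of the $G_\nu$ that become semistable over fixed extensions
of the $F_v$ for $v\mid2$, with weights in a fixed range. Suppose that a lattice for $G_\infty$
is, modulo each $2^k$, a subquotient of a lattice in one of these. Then it is de Rham above 2.
This is the main theorem of \cite{Liu}.
\end{itemize}

In the rest of this section, $R$ and $\cA$ are formed for the group $\Phi$.

\subsection{Lowering the rank}

\begin{proposition}\label{lower}
If $\rk V$ is even, there is a regular form $\Pi'$ of rank $m$ that satisfies \textup{(a)--(c)}, has
the same root number as $\Pi$, and has $\Sel(V_{\Pi'})=\Sel(V_{\Pi'}(-1))=0$.
\end{proposition}

\begin{proof}
\textit{Choice of primes.}
Let $H$ be the kernel of $G_0$ on $V$, and $\mathcal S=\bigoplus_{j=-1}^1\Sel(V(j))$.
The $V(j)$ are absolutely irreducible and non-isomorphic. The Lie algebra of $G_0/H$ is
reductive and has no invariants in them, so $H^1(G_0/H,V(j))=0$. Hence the evaluations at
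elements of $H$ span $\Hom(\mathcal S,V)$.

Let $\mathfrak t\subset\g$ be the centraliser of $\sigma$. For $a\in\mathfrak t$ the form
$\langle au,u'\rangle$ on $V$ is symmetric. So every alternating form on $\mathcal S$ can be written as
$$
  \beta(b,c)=\sum_l\langle a_l\,b(g_l),c(g_l')\rangle-\langle a_l\,b(g_l'),c(g_l)\rangle,
  \qquad g_l,g_l'\in H,\quad a_l\in\mathfrak t.
$$
The space $\Sel(V)$ has even dimension. By (c) and the Euler characteristic formula,
$\dim\Sel(V(-1))=\dim\Sel(V(1))$. So we can choose $\beta$ to be perfect on
$\Sel(V(-j))\times\Sel(V(j))$ for $j=0,1$. Let $(\sigma_i,a_i)$ run over the pairs
$$
  (\sigma,\>a_l)\qquad\text{and}\qquad([g_l,g_l']\,\sigma,\>-a_l),
$$
and choose primes for these $\sigma_i$ as in \S\ref{ssaux}. Let $x\in\Spec R[1/2]$ be the point given
by $V$, and $\mathfrak p\subset R$ its prime ideal.

\smallskip
\textit{Automorphic forms.}
Choose an automorphic representation $\pi$ of $G_m$ with parameter $\Pi$, and a neat level $K$,
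hyperspecial outside $S$, with $\pi^K\ne0$. Let $f=\prod_{v\in S}f_v$ be the operator of
Lemma \ref{test}, scaled to be integral. It acts on $\pi^K$ by a non-zero scalar.

The product of the Iwahori subgroups at the $q_i$ has a quotient $\Delta_\nu=(\Z/2^\nu)^{md}$.
Let $M_\nu$ be the space of $\cO$-valued forms of the weight of $\pi$, with level the kernel of this quotient,
localised at the residual eigensystem of $\pi$. It is an $R$-module, and it is free over
$\cO[\Delta_\nu]$. View this ring as a quotient of $\cO[[T]]=\cO[[T_1,\dots,T_{md}]]$, with augmentation
ideal $\fa$. Then $M_\nu/\fa$ is the space of forms of Iwahori level.

Call a character of $\Delta_\nu$ \emph{regular} if it has trivial stabiliser in the product of the Weyl
groups. Let $Z_\nu$ be the set of Galois representations that occur in $fM_\nu$ with a regular character.
By the condition at $v_0$, each comes from a regular form that satisfies (b) and (c).
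It is a principal series at the $q_i$. Its root number there is 1, since $-1$ maps to 1 in $\Delta_\nu$.
By Lemma \ref{test}, its root numbers above 2 are those of $V$.

Let $\Lambda$ be the polynomial ring over $\cO$ on the first $m$ coefficients of the characteristic
polynomials of the $\tau_i$. It maps to $R$, and it embeds in $\cO[[T]]$ by symmetric functions. The two actions
agree on the regular part of $M_\nu[1/2]$. Let $\mathfrak b=\Lambda\cap\fa$, and let $\hat\Lambda$ and $\hat R$ be
the completions of $\Lambda[1/2]$ at $\mathfrak b$ and of $R[1/2]$ at $x$. Let $J_\infty$ be the limit
of the ideals $J_\nu$ of the $Z_\nu$.

\smallskip
\textit{Claim: $\hat\Lambda\to\hat R/J_\infty$ is injective.}
Choose $u_0\in R$ that vanishes on all eigensystems of level $K$ and of this weight, except $x$. Put
$$
  u_\nu=u_0\prod_i\prod_{j\ne j'}(\alpha_{ij}-q_i\alpha_{ij'})\in R,
$$
where the $\alpha_{ij}$ are the eigenvalues of $\sigma_{i,\nu}$. Then $u_\nu(x)$ has a non-zero limit.
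Where $u_\nu\ne0$, the unramified principal series at the $q_i$ are irreducible, so a form
of Iwahori level comes from level $K$. Hence $u_\nu\mathfrak p$ kills $M_\nu/\fa$, and
$(u_\nu\mathfrak p)^k$ kills $M_\nu/\fa^k$.

Suppose that some non-zero element of $\hat\Lambda$, of order $k-1$ in $T$, maps to 0. Truncate it to
$\Theta\in\Lambda$ modulo $\mathfrak b^k$, and clear denominators. By faithful flatness of completion,
$$
  g\,\Theta\equiv h\pmod{\mathfrak b^kR},\qquad g\in R,\quad g(x)\ne0,\quad h=\lim h_\nu,\quad h_\nu\in J_\nu.
$$
Now $h_\nu f$ kills the regular part of $M_\nu$. The irregular part is killed by a fixed non-zero element of
$\cO[[T]]$. Fix $j$, and let $\Theta$ act through $\cO[[T]]$. By Lemma \ref{free}, the operator
$(g\Theta-h+h_\nu)f$ kills $M_\nu/(\fa^k,2^j)$ for almost all $\nu$. So does $u_\nu^k(h-h_\nu)$,
because $h-h_\nu\to0$. Therefore $\Theta\,u_\nu^kgf$ kills it too.

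By freeness, multiplication by $\Theta$ from $M_\nu/(\fa,2^j)$ to $M_\nu/(\fa^k,2^j)$ has kernel killed by
$2^c$, with $c$ depending only on $\Theta$. So $u_\nu^kgf$ is divisible by $2^{j-c}$ on $M_\nu/\fa$.
Its eigenvalue on $\pi$ has bounded valuation. For large $j$ this is a contradiction, which proves the claim.

\smallskip
\textit{Open conditions.}
By Lemma \ref{limits}(1), the claim still holds if we keep only those points $y\in Z_\nu$ for which
\begin{itemize}
\item $V_y$ is absolutely irreducible over $F_\infty$, and $\sigma_1-1$ is invertible on $V_y$;
\item at each odd $v\in S$, every power of the monodromy operator has rank at least as large on $V_y$ as on $V$.
\end{itemize}
For the second condition, take an inertia element $\iota$ that acts on all our representations as the
exponential of a non-zero multiple of the monodromy. A lower bound $r$ for the rank of $(\iota-1)^j$ follows from
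$\tr\bigwedge^r(z(\iota-1)^j)\ne0$, and this holds at $x$ for a suitable $z\in\cO[\Phi]$.
The second condition gives $\mon(\pi_{y,v})\ge\mon(\pi_v)$. So $w_v(V_y)=w_v(V)$ by Lemma \ref{test}, and
$w(V_y)=w(V)$.

Assume that the proposition is false. Then every remaining $y$ has $\Sel(V_y(-j))\ne0$ for
$j=0$ or $1$. As $\hat\Lambda$ is a domain, we may fix $j$ and shrink $Z_\nu$ accordingly, by
Lemma \ref{limits}(1). Choose a quotient domain $B$ of $\hat R/J_\infty$ into which $\hat\Lambda$ injects.

\smallskip
\textit{A Selmer class that deforms.}
For each $y\in Z_\nu$ choose a cocycle that represents a non-zero Selmer class and vanishes at $\sigma_1$.
Let $X_\nu\subset\bigoplus_yV_y(-j)$ be the $\cA$-module generated by the values of their sum.
These are quotients of a fixed free $\cA$-module, with one generator for each generator of $\Phi$.
Their limit $X_\infty$ is generated by the values of a cocycle of $G_\infty$ that vanishes at $\sigma_1$.
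Its support contains $Z_\infty$, by Lemma \ref{limits}(2).

As $V$ is absolutely irreducible, $\cA\otimes B=\End(V_B)$ for a deformation $V_B$ of $V$
\cite[Thm.~2.22]{Che}. It is self-dual because its trace is, and so it is symplectic because $V$ is.
We have $X_\infty\otimes B=V_B(-j)\otimes Y$, where $Y$ is a finite $B$-module that is not torsion.
In particular $V_B(-j)$ embeds in $X_\infty\otimes B$. By Artin--Rees and (L2), the Artinian quotients of $V_B$ are
de Rham representations of $G_\infty$.

Since $\tau_i$ commutes with $\sigma_i$, it acts on $V_B$ as $\exp(t_i)$, with $t_i\in\mathfrak t\otimes\m_B$ in
an eigenbasis of $\sigma_i$. The coordinates of the $t_i$ give a map $E[[t]]\to B$. A tangent vector of $B$
that kills them gives a class in $\Sel(\g)=0$, by \eqref{fg}. As $B$ is generated by traces, the vector is zero.
So the map is onto. It is injective because $E[[t]]$ is a domain that is finite over $\hat\Lambda$. Hence $B=E[[t]]$.

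Specialise to $E[[\epsilon]]$ by $t_i=\epsilon a_i$, and project $Y\otimes E[[\epsilon]]$ onto a free quotient
of rank one. Modulo $\epsilon^2$ we get a deformation of $V$, given by a cocycle $z$ with values in $\g$ and
$z(\tau_i)=a_i$. We also get a cocycle $b+\epsilon b'$ with values in its twist by $\kappa^{-j}$.
Both are de Rham by (L2), as a de Rham extension of semistable representations is semistable.
The cocycle $b$ is non-zero and vanishes at $\sigma_1$, so it is not a coboundary. It vanishes at the $\tau_i$,
since $\sigma_i-1$ is invertible. Thus $0\ne b\in\Sel(V(-j))$.

\smallskip
\textit{The contradiction.}
We show that $\beta(b,c)=0$ for all $c\in\Sel(V(j))$.

First, $z$ is locally trivial on $S$. Let $\xi$ be a cocycle of $G_0$ with values in $\g^\vee(1)$.
It takes the same value at $\sigma$ and at $[g_l,g'_l]\sigma$. So the right-hand side of (L1) vanishes for $z\cup\xi$.
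By Poitou--Tate duality, $z$ agrees on $S$ with a class in $H^1(G_0,\g)$, and this class lies in $\Sel(\g)=0$.

Map $V(-j)\otimes V(j)$ to $\g^\vee(1)$ by $u\otimes u'\mapsto(a\mapsto\langle au,u'\rangle)$. The class of $b\cup c$
in $H^2(G_{F,S},\g^\vee(1))$ is locally trivial, because it pairs with $a\in H^0(F_v,\g)$ to give
$\inv_v(ab\cup c)=0$. The locally trivial classes are dual to a subspace of $\Sel(\g)$. So
$b\cup c=d\mu$ for a cochain $\mu$, which factors through $G_0$ because it defines a unipotent extension.
Since $db'=-z\cup b$, the cochain
$$
  \omega=b'\cup c-z\cup\mu
$$
is a 2-cocycle with values in $E(1)$.

For $v\in S$ write $z=da_v$ on $G_{F_v}$. Then $\omega$ is cohomologous to $(b'+a_vb)\cup c$. The cocycle
$b'+a_vb$ is the $\epsilon$-part of $b+\epsilon b'$ in the trivialisation given by $a_v$. So it lies in
$H^1_f$ by \eqref{fg}, and $\inv_v\omega=0$.

At the auxiliary primes, $c(\tau_i)=\mu(\tau_i)=0$. So $\omega(\sigma_i,\tau_i)=0$, and
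$$
  \omega(\tau_i,\sigma_i)=\langle b'(\tau_i),c(\sigma_i)\rangle-\mu(\sigma_i)(a_i),\qquad
  b'(\tau_i)=(\sigma-1)^{-1}a_i\,b(\sigma_i).
$$
The second formula holds because $\sigma_i$ and $\tau_i$ commute. As $b$ and $c$ vanish on commutators of $H$, the first terms
cancel in each pair. Also $\mu([g,g']\sigma)-\mu(\sigma)=b(g')\otimes c(g)-b(g)\otimes c(g')$ for $g,g'\in H$.
So the second terms add up to $\pm\beta(b,c)$, which vanishes by (L1). This contradicts the choice of $\beta$.
\end{proof}

\subsection{The root number}

\begin{proposition}\label{eis}
If $\Pi$ satisfies \textup{(a)--(c)} and $\Sel(V)=\Sel(V(-1))=0$, then $w(V)=1$.
\end{proposition}

\begin{proof}
Suppose that $w(V)=-1$, and consider the parameter $\Pi\boxplus1[2]$ for $G_{m+1}$. It is regular by (c).
In the notation of (A3), take $\pi_v=\pi_v^+$ at all finite $v\ne v_0$. Choose $\pi_{v_0}=\pi_{v_0}^\pm$ so that
\begin{equation}\label{minus}
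  \prod_v\sgn(\pi_v)=-1.
\end{equation}
Then $\pi$ is automorphic by (A2). Its Galois representation is $V\oplus1\oplus\kappa$.
Choose $K$ and $f$ for $\pi$ as before.

Use a single auxiliary prime $q$, with Frobenius $\sigma_\nu\to\sigma$. Let $\Delta_\nu=\Z/2^\nu$ be the quotient of
the Iwahori subgroup given by the first coordinate of the torus. Let $U$ be the Hecke operator of the
first coordinate cocharacter. Suppose that $\Delta_\nu$ acts on an eigenform by $\theta$, with $\theta^2\ne1$. Then its parameter
at $q$ has exactly two ramified characters, which restrict to $\theta^{\pm1}$. On the $\theta$-part $U$ acts by a scalar.
We normalise $U$ by a power of $q$ so that this scalar is the eigenvalue of $\sigma_\nu$ on one of the two.
The representation $\pi_q$ is induced from unitary characters and the trivial representation of $\SO_3$.
So it has an Iwahori-fixed $U$-eigenvector with eigenvalue $1$ or $q$.

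Put $R'=R[[U-1]]$, and let $x$ be its point $(V\oplus1\oplus\kappa,\>U=1)$. Define $M_\nu$ as before, now
localised at the maximal ideal of $R'$. Let $Z_\nu$ be the set of points of $R'$ that occur in $fM_\nu$ with
$\theta^2\ne1$. If $h_\nu$ vanishes on $Z_\nu$, then by Lemma \ref{free} the operator $h_\nu f$ kills $M_\nu/(\fa,2^j)$
for almost all $\nu$. Evaluating on the eigenvector above gives $(\lim h_\nu)(x)=0$. Hence $x\in Z_\infty$.

\smallskip
\textit{Reducibility.}
Let $P=(X-U)(X-q/U)$. Let $Q$ be the quotient of the characteristic polynomial of $\sigma_\nu$ by $P$.
The remainder vanishes on $Z_\nu$. In the limit, $P$ and $Q$ are coprime at $x$, so we may assume that they are coprime
on $Z_\nu$. For $y\in Z_\nu$ with Galois representation $\rho_y$, the element $e=Q(\sigma_\nu)$ then has a 2-dimensional image
$W_y\subset\rho_y$. Let $Z'_\nu$ be the set of $y$ for which $W_y$ is not Galois stable. We show that $x\notin Z'_\infty$.

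Let $\mathcal P_\nu$ be the $\cA\otimes R'$-submodule of $\prod_y\End(\rho_y)$ generated by $e$. Then
$\mathcal P_\nu/e\mathcal P_\nu$ has $Z'_\nu$ in its support. By Lemma \ref{limits}(2), it is enough to show that $e$ is
surjective on the fibre $\mathcal P$ of $\mathcal P_\infty$ at $x$.

This fibre is a de Rham representation of $G_\infty$, by (L2). Its constituents are among $V$, $1$ and $\kappa$.
It is generated by a vector killed by $(\sigma-1)^2$, so it has no quotient $V$. A de Rham extension of $\kappa^j$ by $V$
is trivial on $\tau$, as $\sigma-1$ is invertible on $V$. So it gives a class in $\Sel(V(-j))$, and it splits for $j=0,1$.
Hence if $V$ were a constituent of $\mathcal P$, it would be a quotient. All the constituents are therefore
$1$ or $\kappa$, and $e$ acts on them by $Q(1)\ne0$, as required.

So we may assume that $\rho_y=V_y\oplus W_y$ for all $y\in Z_\nu$.

\smallskip
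\textit{The large summand.}
The coefficients of the characteristic polynomials on $V_y$ are integral over those on $\rho_y$.
Finitely many of them generate each deformation ring in dimension $2m$. So the points $(y,V_y)$ lie on a
fixed finite $R'$-algebra, which records such decompositions. By Lemma \ref{limits}(3), their limit has a point above $x$.
At this point the large summand is $V$, since $V$ is irreducible of dimension $2m>2$.

We may therefore impose open conditions on $V_y$ that hold for $V$. Assume that $V_y$ is irreducible, and that no two eigenvalues of
$\sigma_\nu$ on it have ratio $q$. Then $V_y$ is symplectic. It is unramified at $q$, because the two ramified characters
lie in $W_y$. So it is a representation of the fixed group $G_0$.

Consider the Zariski closure of $V$ and all these $V_y$, in the deformation space for $G_0$. By (L2) its tangent space
at $V$ embeds in $\Sel(\g)=0$, as in the previous proof. So $V$ is an isolated point, and $V_y=V$ is an open condition too.
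We conclude that some $y\in Z_\nu$ has $\rho_y=V\oplus W_y$.

\smallskip
\textit{The parameter.}
Let $\pi'$ be an automorphic representation that gives $y$ and is not killed by $f$. Let $\Pi'$ be the constituent of its
parameter that contains $\theta$ at $q$. Since $\theta$ occurs once and $\Pi'$ is self-dual, $\Pi'$ is a regular form, and
$V_{\Pi'}$ is either $W_y$ or $V\oplus W_y$.

Suppose it is $V\oplus W_y$. By (A7), choose $\ell$ prime to $q$ such that the $\ell$-adic representation $r'$ of $\Pi'$ is irreducible.
Let $r$ be the $\ell$-adic representation of $\Pi$. The characteristic polynomials on $r$ divide those on $r'$.
So every element of $\ker r$ has eigenvalue 1 on $r'$ with multiplicity at least $2m$. Average the trace over a maximal
compact subgroup of the Zariski closure of $r'(\ker r)$, which is reductive. We find that $\ker r$ fixes a subspace of dimension
at least $2m-2>0$. By irreducibility it acts trivially. But it contains the inertia group at $q$, where $r'$ is ramified.

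Hence $\pi'$ has the generic parameter $\Pi\boxplus\Pi'$, with $\Pi'$ of rank 1.

\smallskip
\textit{Signs.}
We compare $\sgn(\pi'_v)$ with $\sgn(\pi_v)$. At a real place, $\Pi'$ has weight $\frac12$, so they agree by (A2).
At a finite place outside $S$, the representation $\Pi'_v$ is a principal series, and both signs are $+1$.
If $v\in S$ and $\pi_v=\pi^+_v$, then Lemma \ref{test} shows that $\Pi'_v$ has trivial inertial type and trivial monodromy,
so both signs are again $+1$. If $\pi_{v_0}=\pi_{v_0}^-$, then $\pi'_{v_0}=\pi_{v_0}$ as it is supercuspidal, and both signs
are $-1$ by (A3). So $\prod_v\sgn(\pi'_v)=-1$ by \eqref{minus}. For a generic parameter this contradicts (A2).
\end{proof}

\section{Proof of Theorem A}
\label{sproof}

Say that $V$ has \emph{no self-twists} if $V\not\cong V\otimes\chi$ for every non-trivial character $\chi$ of
$\Gal(F_\infty/F)$. Only finitely many $\chi$ matter, so this is an open condition. An absolutely irreducible
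$V$ with no self-twists stays absolutely irreducible over $F_\infty$.

\begin{proposition}\label{definite}
Let $m$ be as in Theorem \ref{icore}, and let $V$ come from an automorphic representation of $G_m$ with a generic parameter.
\begin{itemize}
\item[(1)] If $V$ is absolutely irreducible on the inertia group at an odd place, then $s(V)=1$.
\item[(2)] We have $\delta(\tau)=1$ for every irreducible symplectic Weil representation $\tau$ of $\Q_2$.
\item[(3)] If $V$ has no self-twists, then $s(V)=1$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{types}, $V$ is linked to the representation of a form that is spherical above 2. The hypothesis is open,
so we can keep it. By Lemma \ref{weights}(1), this is linked to another such representation $V'$, with large weights
and with either value of $w_\infty$. The root numbers at the odd places do not change, by Proposition \ref{linked},
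and those above 2 are trivial. So we can arrange that $w(V')=-1$. Then $\rk V'$ is odd by Theorem \ref{core}.
Also $\delta(V')=1$ by Proposition \ref{defect}. So $s(V)=s(V')=1$ by \eqref{spure}.

(2) Let $\phi$ be a sum of distinct irreducible symplectic Weil representations of $\Q_2$, of dimension at least 4.
Take $F$ real quadratic with 2 split. By (A4) and (A5), there is a regular form with parameter $\phi$ at one place
above 2, simple supercuspidal at one odd place, unramified elsewhere, and with large weights chosen so that $w=-1$.
Its Selmer rank is odd by Theorem \ref{core}, and $s=1$ by (1). So $\delta(\phi)=1$ by \eqref{spure}.
Apply this to $\phi=\tau'$ and $\phi=\tau\oplus\tau'$, with $\tau'$ irreducible of large dimension.

(3) Argue as in (1), using a fixed simple supercuspidal type at each place above 2. This fixes the local parameters
there, and it gives (b) and irreducibility. Having no self-twists then gives (a). Finally $\delta(V')=1$ by (2) and
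Proposition \ref{defect}.
\end{proof}

Call a regular form \emph{special} if its local parameter is irreducible at some finite place, for example if it
is supercuspidal or Steinberg there.

Let $\Pi$ be a regular form of rank $m$. A \emph{partner} of $\Pi$ is a regular form $\Pi'$ of rank $m'>m$, with
$m+m'\equiv3\bmod4$, that is simple supercuspidal at an odd place, and such that $\Pi\boxplus\Pi'$ occurs on $G_{m+m'}$.
A self-twist of $V_\Pi\oplus V_{\Pi'}$ would preserve $V_{\Pi'}$, which is irreducible over $F_\infty$. So there are none, and
Proposition \ref{definite}(3) gives
\begin{equation}\label{partner}
  s(V_\Pi)\,s(V_{\Pi'})=1.
\end{equation}

\begin{proposition}\label{special}
We have $s(V_\Pi)=1$ for every special $\Pi$. Moreover, the local defect $\delta$ is always trivial.
\end{proposition}

\begin{proof}
Suppose $\Pi$ has an irreducible parameter at $v$. By (A5), choose $\Pi'$ of a suitable rank, with large weights,
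supercuspidal at $v$ and simple supercuspidal at an odd place. Both local signs occur at $v$, so $\Pi'$ is a partner.
Two special forms whose ranks agree mod 4 have a common partner. By \eqref{partner}, $s(V_\Pi)=c_m$ depends only on
$m\bmod4$ and $F$, and $c_0c_3=c_1c_2=1$. We have $c_3=1$ by Proposition \ref{definite}(1).

All but finitely many $j$-invariants in $F$ are modular \cite[Thm.~5]{FLS}. So there is a modular elliptic curve over $F$
with good reduction above 2 and multiplicative reduction at some odd place. It satisfies the 2-parity conjecture, as does every
elliptic curve with non-integral $j$-invariant over a totally real field \cite{DD2}. Its defect is trivial, so $c_1=1$ by
\eqref{spure}. This proves the first claim.

Now apply the first claim and \cite{DD2} to an elliptic curve over $\Q$ with split multiplicative reduction at 2.
By \eqref{spure}, $\delta(\St)=1$. The second claim follows from Propositions \ref{defect} and \ref{definite}(2).
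\end{proof}

This completes the proof of Theorem \ref{ilocal}. From now on, \eqref{spure} says that \emph{a pure $V$ satisfies the
2-parity conjecture if and only if $s(V)=1$.}

\begin{proof}[Proof of Theorem \ref{main}]
(1) First suppose that the weights of $\Pi$ are large and far apart. Choose $\Pi'$ by (A5), of a suitable rank and simple
supercuspidal at an odd place, with all its weights above those of $\Pi$. If $\Pi\boxplus\Pi'$ does not occur, choose $\Pi'$ again,
with its smallest weight at one real place just below the largest weight of $\Pi$. By (A2) this changes the sign at that place.
So $\Pi$ has a partner. It is special, and $s(V_\Pi)=1$ by \eqref{partner}.

In general, Lemma \ref{weights}(2) links $V_\Pi$ to $W\oplus W^*\oplus\bigoplus_iV_{\Pi_i}$, with the $\Pi_i$ as above.
So $s(V_\Pi)=1$ by Lemma \ref{hyp} and Proposition \ref{linked}.

(2) By (A7) there is a totally real Galois extension $F'/F$ such that $V$ is a sum of representations $V_\Pi$ over every
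intermediate field $F_i$ with $F'/F_i$ solvable. In particular $V$ is pure. By Solomon's induction theorem, the trivial character of
$\Gal(F'/F)$ is an integer combination $\sum n_i\mathrm{Ind}_{F_i}^F\mathbf 1$ over such fields. Hence
\begin{equation}\label{solomon}
  s(V)=\prod_i s(V|_{F_i})^{n_i},
\end{equation}
which is 1 by (1).

(3) We omit the Tate twists. We show that $s(V_1\otimes\dots\otimes V_r)=1$ over every totally real field,
provided that $V_1,\dots,V_k$ are members of regular systems whose tensor product has distinct Hodge--Tate weights, and the other
factors are Tate modules as in (3). For $k=r$ this is (2), and we use downward induction to reach $k=0$.

By Faltings' theorem, $V_{k+1}$ is a sum of irreducible symplectic representations and a representation $W\oplus W^*$.
The latter contributes trivially, by Lemma \ref{hyp}. So replace $V_{k+1}$ by one irreducible symplectic summand.
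By Lemma \ref{surfaces} and \eqref{solomon}, we may assume that it is linked to an irreducible $V_\Pi$.
By Lemma \ref{weights}(2), we may take the weights of $\Pi$ so large and far apart that
$V_1\otimes\dots\otimes V_k\otimes V_\Pi$ has distinct Hodge--Tate weights. Every representation in this chain of links is pure.
Tensoring with the other factors takes irreducible families to irreducible families, and pure representations to pure ones.
So it preserves these links, and we are in the case $k+1$.
\end{proof}

\section{Appendix A. Automorphic representations}

We use the following results. Those that rest on \cite{Art} are unconditional by \cite{AGIKMS,HD}.

\begin{itemize}
\item[(A1)] (Galois representations) For a regular form $\Pi$, the representation $V_\Pi$ is symplectic and pure, and matches
$\Pi$ under the local Langlands correspondence at every finite place \cite[Thm.~2.1.1]{BLGGT}, \cite{Car}.

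\item[(A2)] (Multiplicity formula \cite{Art,Tai}; see also \cite{CR}) A discrete automorphic representation of split $\SO_{2m+1}$
or of $G_m$ has a parameter $\boxplus\Pi_i[d_i]$, called \emph{generic} if all $d_i=1$. In regular weight it has a symplectic Galois
representation. If the parameter is not generic, Frobenius elements have two eigenvalues with ratio $q_v$, a closed condition that fails
at pure points.

For a cuspidal parameter $\Pi$, every member of the packet is automorphic. For a parameter $\Pi\boxplus\psi'$ with two terms, let
$\sgn(\pi_v)$ be the value of the character of $\pi_v$ at the element acting by $-1$ on $\psi'$ only. Then $\pi$ is automorphic if and only if
$\prod_v\sgn(\pi_v)$ is $1$ when $\psi'=\Pi'$, and $w(V_\Pi)$ when $\psi'=1[2]$. At a compact real place the sign depends only on
the positions of the weights of $\psi'$, and it changes when one of them crosses one weight of $\Pi$. At a finite place the sign $+1$ always
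occurs. It is the only one if $\Pi'_v$ is a principal series, and both occur if the two local parameters are irreducible and distinct.

\item[(A3)] (Local packets \cite[Prop.~7.4.1]{Art}, \cite{Moe,Xu}) The cuspidal support of any member of a packet determines the
semisimplified Weil representation of the parameter. Let $\phi$ be tempered. The packet of $\phi\oplus1[2]$ has a member $\pi^+$
of sign $+1$, with Langlands parameter $\phi\oplus|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$. If $\phi$ is an irreducible Weil representation,
there is one more member $\pi^-$, of sign $-1$. It is supercuspidal, and it is also the member of sign $-1$ of the tempered packet
of $\phi\oplus\St$.

\item[(A4)] (Simple supercuspidals \cite{Oi,AHKO}) Over any $p$-adic field, including $p=2$, a simple supercuspidal representation of split
$\SO_{2m+1}$ is compactly induced from a character of a compact open subgroup. It lifts to a simple supercuspidal representation of
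$\GL_{2m}$, whose parameter is irreducible on inertia.

\item[(A5)] (Globalisation) There are regular forms with any given weights, and with given local parameters of supercuspidal representations
of $\SO_{2m+1}$ at finitely many places \cite{Clo}. If $G_m$ exists and the weights are large and far apart, they can be taken unramified
elsewhere, because the identity term then dominates the trace formula \cite[\S1]{CC}. We always prescribe one irreducible local parameter,
which makes the global parameter cuspidal.

\item[(A6)] (Adjoint Selmer groups \cite{Tho}, extending \cite{NT}) If $V_\Pi$ is absolutely irreducible over $F_\infty$, then
$H^1_f(F,\mathfrak{sp}(V_\Pi))=0$.

\item[(A7)] (Patrikis--Taylor \cite{PT}) The $\ell$-adic representations of a regular form are irreducible for a set of $\ell$ of positive
density. A regular system becomes a sum of systems of regular forms over a totally real Galois extension $F'/F$, and over every intermediate
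field over which $F'$ is solvable.
\end{itemize}

Let $\pi$ be an irreducible representation of split $\SO_{2m+1}(F_v)$. Put $\mon(\pi)=\sum(k^3-k)/12$, summed over the sizes $k$ of the Jordan blocks of
the monodromy operator of its Langlands parameter. This does not decrease when the ranks of the powers of that operator increase.

\begin{lemma}[Test operators]\label{test}
If $\pi^K\ne0$, there is an element $f$ of the Hecke algebra of level $K$ that acts as the identity on $\pi^K$, and has the following property.
If $\pi'$ is irreducible and $f\pi'\ne0$, then $\pi'$ lies in the Bernstein component of $\pi$. If $\pi'$ is also tempered, then
$\mon(\pi')\le\mon(\pi)$. If both are tempered and equality holds, they have the same root number.
\end{lemma}

\begin{proof}
The tempered representations in the component of $\pi$ lie in finitely many families $\mathrm{Ind}(\xi\chi)$. Here $\xi$ is a discrete series
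of a Levi subgroup, and we let $\chi$ run over all its unramified characters. On the unitary members of a family, $\mon$ and the root number are constant.

Let $J$ be the annihilator of the families in which $\pi$ never occurs as a subquotient. The Hecke algebra is finite over its centre, so every
simple module killed by $J$ is a subquotient in one of these families. Hence $J$ does not kill $\pi^K$, and by Burnside's theorem some $f\in J$
acts on it as the identity. Multiply $f$ by the Bernstein idempotent.

Now let $\pi'$ be tempered, with $f\pi'\ne0$. Then $\pi$ is a subquotient of some $\mathrm{Ind}(\xi\chi)$ in the family of $\pi'$. Let $\lambda$ be the
Langlands exponent of $\pi$. Computing the sum of the squares of the real exponents of the Weil representation in two ways gives
$$
  \mon(\pi)+2\|\lambda\|^2=\mon(\pi')+2\|\mathrm{Re}\,\chi\|^2.
$$
We have $\|\lambda\|\le\|\mathrm{Re}\,\chi\|$ by \cite[XI.2.13]{BW}, which gives the inequality. If $\lambda=0$ and equality holds, then $\chi$ is unitary.
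\end{proof}

The next two lemmas are standard consequences of the theory of completed cohomology and of congruences between traces.

\begin{lemma}[Change of type]\label{types}
Let $\chi$ be a smooth character of a compact open subgroup $K_2\subset G_m(F\otimes\Q_2)$. Fix a neat level away from 2. The Galois representations of
the forms that contain $\chi$ are Zariski dense among those of all forms, of any weight and any level above 2.
\end{lemma}

\begin{proof}
The space of continuous forms of this tame level is a finite sum of copies of $C(K_2,E)$. The products of $\chi$ with polynomial functions are dense in it,
and they are classical forms that contain $\chi$. The ring $R$ acts continuously on the localisation at a residual eigensystem. So an element that
kills these forms kills all forms.
\end{proof}

\begin{lemma}[Change of weight]\label{weights}
Below, `large weights' are weights that exceed a given bound, and differ from each other by more than that bound at each real place.
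\begin{itemize}
\item[(1)] A form on $G_m$ that contains $\chi$ is in the Zariski closure of forms that contain $\chi$, have large weights and have a prescribed value of $w_\infty$.
\item[(2)] Every $V_\Pi$ is in the Zariski closure of representations $W\oplus W^*\oplus\bigoplus V_{\Pi_i}$, where the $\Pi_i$ are regular forms with large weights.
\end{itemize}
\end{lemma}

\begin{proof}
Use $G_m$ in (1), and the split group with $\chi=1$ in (2). Fix a neat level. For a highest weight $\lambda$, let $\Lambda_\lambda(h)$ be the alternating
trace of an integral unramified Hecke operator $h$ on cohomology with coefficients in $V_\lambda\otimes\chi^{-1}$. This cohomology is computed by a finite free complex
over $\cO[[K_2]]$, on which $h$ acts by a chain map. So $\Lambda_\lambda(h)$ is the integral of $\tr V_\lambda$ against an integral measure on $K_2$ that does not
depend on $\lambda$.

Weyl's formula writes $\tr V_\lambda$ as the image of $e^\lambda$ under an operator that is linear over the ring of characters. The Weyl group,
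acting on $\lambda+\rho$, changes this image only by a sign. Evaluate the characters at an element of $K_2$, modulo $2^j$. The group ring of the weight lattice becomes a finite ring of
bounded order, in which the $e^\lambda$ are units. Therefore, if $\lambda'+\rho$ tends profinitely to a Weyl conjugate of $\lambda+\rho$, then
$\Lambda_{\lambda'}\to\pm\Lambda_\lambda$ uniformly in $h$.

On any finite set of eigensystems, an element of $R$ agrees with a Hecke operator. So if $h\in R$ vanishes on all the eigensystems of the weights $\lambda'$, then
$\Lambda_\lambda(hR)=0$. Hence every eigensystem of weight $\lambda$ with non-zero Euler characteristic is in their closure. We can take the $\lambda'$ to have large weights.

In (1) there is only $H^0$, so the Euler characteristic is positive. Replacing one weight $h$ by a positive number congruent to $-h$ changes $(-1)^{h+1/2}$.
So either value of $w_\infty$ can be arranged.

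In (2), every eigensystem comes from a cohomological cuspidal representation of a Levi subgroup \cite{Fra}. The general linear factors have Galois representations \cite{HLTT},
which give $W\oplus W^*$. For large weights the orthogonal factor has a generic parameter. By strong multiplicity one, the eigensystem of $\Pi$ comes only from the packet of $\Pi$.
Its members are discrete series at infinity and contribute in the middle degree only, so the Euler characteristic is not zero.
\end{proof}

\begin{lemma}[Abelian surfaces]\label{surfaces}
Let $V$ be an absolutely irreducible symplectic summand of $V_2A\otimes E$, with $\dim A\le2$. There is a totally real Galois extension $F'/F$ such that, over every intermediate
field over which $F'$ is solvable, $V$ is linked to an irreducible $V_\Pi$.
\end{lemma}

\begin{proof}
If $\dim V=2$, then $V$ belongs to an irreducible regular system. By \cite[Thm.~5.4.1]{BLGGT} it is itself of the form $V_\Pi$ over these fields.

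Let $\dim V=4$. We first show that over these fields $V$ is irreducible, and comes from a cuspidal representation of $\GL_4$ of symplectic type, with the archimedean
parameters of an abelian surface. The possibilities are listed in \cite[\S9.2]{BCGP}. For Galois types $\mathbf A$ and $\mathbf B[C_2]$ the claim is
\cite[Thm.~9.2.8]{BCGP}, with solvable descent. There are three other cases:
\begin{itemize}
\item $V$ is induced from a character along a Galois extension of degree 4;
\item $V$ is induced along a quadratic extension from a character times a 2-dimensional Artin representation with solvable image;
\item $V=V'\otimes\alpha$, with $V'$ in an odd regular compatible system of rank 2 and $\alpha$ a dihedral Artin representation.
\end{itemize}
Here automorphy follows from automorphic induction, Langlands--Tunnell, and the potential modularity of $V'$ over a field disjoint from the endomorphism field of $A$.
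The type is symplectic because $L(\bigwedge^2V(-1),s)$ has a pole at $s=1$. Indeed, this representation contains $\mathbf 1$, and it is a sum of potentially abelian
representations and twists of $\mathrm{Sym}^2V'$.

By (A2) for $\SO_5=\mathrm{PGSp}_4$, the representation $V$ now comes from a holomorphic Hilbert--Siegel cusp form $\phi$ of parallel weight 2. We raise the weight as in
\cite{Tay}. For a fractional ideal $\mathfrak c$, consider the finitely many isometry classes of even $\mathfrak c$-modular lattices in the sum of eight squares over $F$.
Each has a genus 2 theta series of weight 4. It is congruent to 1 mod 2, as non-zero vectors pair off with their negatives. Multiply these series over the classes, and raise
the product to a power that makes the weight independent of $\mathfrak c$. Similitudes and scaling by ideals permute the factors. So we get a holomorphic form
$\vartheta$ on $\mathrm{PGSp}_4$ of positive parallel weight, spherical outside $S$. Its Fourier expansion is 1 mod 2 at every finite adelic point that is trivial on $S$.

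Scale $\phi$ so that its expansions at these points are 2-integral and not all zero modulo the maximal ideal \cite{Shi}. The forms with integral expansions make up a Hecke-stable
lattice, in which $\phi\,\vartheta^{2^j}$ is an eigenform mod $2^j$ with the eigenvalues of $\phi$. So an element of $R$ that vanishes on all cusp forms of these weights
vanishes at $V$. These weights are regular. As irreducibility is an open condition, $V$ is linked to an irreducible $V_\Pi$.
\end{proof}

\section{Appendix B. Limits of closed sets}

Fix a non-principal ultrafilter on the indices $\nu$, so that every sequence in a compact Hausdorff space has a limit. Let $R$ be a complete Noetherian semi-local
$\cO$-algebra with finite residue fields and radical $\m$.

For submodules $Y_\nu$ of a finite $R$-module $X$, put $Y_\infty=\{\lim y_\nu\mid y_\nu\in Y_\nu\}$. For $X_\nu=X/Y_\nu$, put $X_\infty=X/Y_\infty$. For each $k$ we have
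$X_\infty/\m^k=X_\nu/\m^k$ for almost all $\nu$. For sets $Z_\nu$ of points of $\Spec R[1/2]$ with ideals $J_\nu\subset R$, let $Z_\infty$ be the zero set of $J_\infty$.

\begin{lemma}\label{limits}
\begin{itemize}
\item[(1)] The limit ideal of $Z_\nu\cup Z'_\nu$ contains $J_\infty J'_\infty$. Suppose that $g_\nu\to g$ and $g(x)\ne0$. Then removing the zeros of $g_\nu$ from $Z_\nu$ does not change the
localisation of $J_\infty$ at $x$.
\item[(2)] If $Z_\nu\subset\Supp X_\nu$ for all $\nu$, then $Z_\infty\subset\Supp X_\infty$.
\item[(3)] Let $R'$ be finite over $R$, and let $Z'_\nu$ be a set of its points that maps onto $Z_\nu$. Then $Z'_\infty$ maps onto $Z_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Multiply the sequences.
(2) The Fitting ideal of $X_\infty$ is generated by determinants of matrices of relations. Each of these is a limit of such determinants for the $X_\nu$, which lie in $J_\nu$.
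(3) Apply (2) to the $R$-modules $R'/J'_\nu$.
\end{proof}

\begin{lemma}\label{free}
Let $\cO[[T]]=\cO[[T_1,\dots,T_n]]$, with augmentation ideal $\fa$. Let $M_\nu$ be free over its quotient $\cO[(\Z/2^\nu)^n]$, and let $0\ne P\in\cO[[T]]$. For any $j$ and $k$, we have
$M_\nu[P]\subset(\fa^k,2^j)M_\nu$ for almost all $\nu$.
\end{lemma}

\begin{proof}
Otherwise there are $y_\nu\in\cO[[T]]$ outside $(\fa^k,2^j)$ such that $Py_\nu$ vanishes in the group ring. Their limit is a non-zero element of the domain $\cO[[T]]$ killed by $P$.
\end{proof}

\end{document}
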